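\documentclass[10pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\def\R{\mathbb{R}}
\def\dist{\mathrm{dist}}
\def\supp{\mathrm{supp}\,}
\def\HH{\mathcal{H}}
\def\LL{\mathcal{L}}
\def\FF{\mathfrak{F}}
\def\eps{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Partial regularity of the free boundary for the porous medium equation with general initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the moving free boundary of non-negative solutions to $u_t=\Delta u^m$, $m>1$, in $\R^n$, $n\ge2$. The initial datum is only assumed to be bounded and integrable. We prove that the arrival time of the front is locally Lipschitz, that the pressure is non-degenerate, and that the front has locally finite $\HH^{n-1}$ measure at every time. Our main result is partial regularity. The moving free boundary is a $C^\infty$ hypersurface of $\R^{n+1}$ outside a closed set of Hausdorff dimension at most $n-\frac23$, and at almost every time its singular points form an $\HH^{n-2}$-null set. In the plane, the moving front is therefore smooth at almost every time.
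\end{abstract}

\noindent{\bf Keywords}: Porous medium equation, free boundary regularity, arrival time, singular set.

\smallskip
\noindent{\bf MSC2020}: 35B65, 35K65, 35R35, 76S05.

\section{Introduction}

This paper is about the smoothness of the interface of a gas that spreads through a porous medium. For $m>1$ and $n\ge2$, the density $u\geq0$ solves the Cauchy problem
\begin{equation}\label{PME}
u_t=\Delta u^m\quad\text{in }\R^n\times(0,\infty),\qquad u(\cdot,0)=u_0 .
\end{equation}
The pressure $v:=\frac{m}{m-1}u^{m-1}$ then solves, formally, the one-phase problem
\begin{equation}\label{press}
\left\{
\begin{array}{rclcl}
v_t&=&(m-1)v\Delta v+|\nabla v|^2&\text{in}&\{v>0\},\\
v_t&=&|\nabla v|^2&\text{on}&\partial\{v>0\}.
\end{array}
\right.
\end{equation}

The diffusion in \eqref{press} degenerates exactly on the free boundary, and singularities do form there. Fronts collide, and holes in the support close with unbounded speed \cite{AG93}, in some cases along non-radial self-similar profiles \cite{AA01}. The known regularity results fall into three groups (see \cite{V07} for a general account).

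\begin{enumerate}
\item \textit{One space dimension.} Once an interface has started to move, it is $C^1$ by the work of Caffarelli and Friedman \cite{CF79}. It is in fact smooth \cite{AV87} and analytic \cite{An88}.

\item \textit{Several dimensions -- large times or special data.} For compactly supported data, Caffarelli, V\'azquez and Wolanski \cite{CVW87} proved that the pressure and the interface are Lipschitz after a time by which all holes have closed. For non-degenerate initial data they also bounded the speed of the front from below. In that setting the interface is eventually $C^{1,\alpha}$ (Caffarelli and Wolanski \cite{CW90}) and $C^\infty$ (Koch \cite{K99}). Kienzler, Koch and V\'azquez \cite{KKV18} showed that flat solutions are smooth, and deduced smoothness for large times without any non-degeneracy of the data. Smoothness is also known for short times when the data are regular and non-degenerate \cite{DH98}, and for all times under a concavity assumption \cite{DHL01}.

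\item \textit{Several dimensions -- general data and all times.} Here the basic result is that of Caffarelli and Friedman \cite{CF80} from 1980: the moving free boundary is the graph $t=S(x)$ of a H\"older continuous function. Upper bounds for the Hausdorff dimension of the front, under hypotheses on the data, appear in the work of Tong and Zhang \cite{TZ24} on tumor growth models.
\end{enumerate}

These results leave open whether the free boundary of a general solution is smooth at most of its points during the period in which collisions and focusing occur. Theorems of this kind exist for mean convex mean curvature flow \cite{W00} and for the Stefan problem \cite{FRS24}, and they rest on monotonicity formulas. We know of no such theorem for \eqref{PME}, even in the plane and for smooth non-degenerate data. We prove one here, for all $m>1$ and $n\ge2$.

\subsection{Assumptions and main results}

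Our only assumption is
\begin{equation}\label{data}
u_0\in L^1(\R^n)\cap L^\infty(\R^n),\qquad u_0\ge0,\qquad u_0\not\equiv0 .
\end{equation}
A constant is \textit{universal} if it depends only on $n$ and $m$. We write
$$
\Omega:=\R^n\setminus\supp u_0,\qquad d(x):=\dist(x,\supp u_0),\qquad \FF(t):=\partial\{v(\cdot,t)>0\}\cap\Omega .
$$
Thus $\FF(t)$ is the \textit{moving front}. The remaining free boundary points lie in $\supp u_0$ and have not moved yet. No regularity can hold at those points, because an arbitrarily rough support stays at rest for a while if $u_0$ decays fast enough at its boundary.

For $x\in\Omega$ and $B_r(x_0)\subset\Omega$, the \textit{arrival time} and its lower oscillation are
$$
S(x):=\inf\{t>0:u(x,t)>0\},\qquad \tau(x_0,r):=S(x_0)-\inf_{B_r(x_0)}S .
$$
Our first result replaces the H\"older estimate of \cite{CF80} by a scale invariant Lipschitz estimate.

\begin{theorem}[{\bf Optimal Lipschitz regularity}]\label{T1}
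There is a universal $C_0\geq 1$ such that, for every ball $B_r(x_0)\subset\Omega$,
\begin{equation}\label{lip}
|S(x)-S(y)|\le C_0\,\frac{\tau(x_0,r)}{r}\,|x-y|\qquad\text{for }x,y\in B_{r/C_0}(x_0).
\end{equation}
In particular, $S$ is locally Lipschitz and $|\nabla S|\le C_0S/d$ a.e. in $\Omega$.
\end{theorem}

The free boundary over $\Omega$ is the graph of $S$, and $\FF(t)=\{S=t\}$. Theorem \ref{T1} says that the front moves with speed at least $d/(C_0t)$. This forces linear growth of the pressure.

\begin{theorem}[{\bf Non-degeneracy and finite perimeter}]\label{T2}
There is a universal $c>0$ such that, for every $t>0$ and $x_0\in\FF(t)$,
$$
\sup_{B_r(x_0)}v(\cdot,t)\ge c\,\frac{d(x_0)}{t}\,r\qquad\text{for }0<r\le\frac{d(x_0)}{2C_0}.
$$
Moreover, $\HH^{n-1}(\FF(t)\cap K)<\infty$ for every $t>0$ and every compact $K\subset\Omega$.
\end{theorem}

\begin{definition}
A point $x_0\in\Omega$ is \textit{regular} if $v=\Phi^+$ in a neighborhood of $(x_0,S(x_0))$, for some $\Phi\in C^\infty$ with $\nabla\Phi\neq0$. The other points form the \textit{singular set} $\Sigma$, which is closed in $\Omega$.

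We say that $S$ is \textit{$\eta$-flat} in $B_r(x_0)\subset\Omega$, with slope $\xi\in\R^n\setminus\{0\}$, if $r|\xi|\le\eta S(x_0)$ and
$$
|S(x)-S(x_0)-\xi\cdot(x-x_0)|\le\eta\, r|\xi|\qquad\text{in }B_r(x_0).
$$
\end{definition}

At a regular point, \eqref{press} gives $\Phi_t=|\nabla\Phi|^2>0$. Hence $S$ is smooth nearby and $\nabla S\ne0$. The next theorem is a converse. Its hypothesis involves the front alone.

\begin{theorem}[{\bf Flatness implies $C^\infty$}]\label{T3}
There is a universal $\bar\eta>0$ such that, if $S$ is $\bar\eta$-flat in $B_r(x_0)$, then all points of $B_{r/320}(x_0)$ are regular. Consequently, $x_0$ is regular if and only if $S$ is differentiable at $x_0$ and $\nabla S(x_0)\neq0$.
\end{theorem}

Our main result estimates the set where this criterion fails.

\begin{theorem}[{\bf Partial regularity}]\label{T4}
Let $u$ solve \eqref{PME} under assumption \eqref{data}. Then:
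\begin{enumerate}
\item[(a)] $\HH^{n-2}(\Sigma\cap\FF(t))=0$ for almost every $t>0$. In particular, if $n=2$, then all points of $\FF(t)$ are regular for almost every $t$.
\item[(b)] The Hausdorff dimension of $\Sigma$, and of the graph of $S$ over $\Sigma$, is at most $n-\frac23$.
\end{enumerate}
\end{theorem}

\subsection{Main obstacles and strategy of the proofs}

One step of our proof adapts an argument by which da Silva, Rampasso, Ricarte and Vivas \cite{dSRRV} extended De Silva's method \cite{DeS11} to degenerate elliptic one-phase problems. Its key idea is that the degeneracy can be bypassed near a planar solution. A gap between the solution and the plane is first spread in the interior. A barrier with gradient close to $e_n$ then carries the gap to the free boundary. Flatness itself is produced by blow-up and a Liouville theorem. For \eqref{press} we meet three obstacles.

\begin{enumerate}
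\item \textbf{The slope at the front is not prescribed.} It could vanish or blow up, so compactness of blow-ups is not automatic. We obtain it from \eqref{lip}, which is invariant under independent dilations of $x$ and $t$. The proof applies Bernstein's method to the Baiocchi--Duvaut type transform $w=\int_0^tu^m\,ds$. We control the cut-off terms through $\Delta w$, in the spirit of Caffarelli's sup-convolutions with variable radii \cite{Caf87}.

\item \textbf{Flatness of the front is not flatness of the solution.} The theorem of \cite{KKV18}, which we use in place of an improvement of flatness iteration, needs the latter. A flat front gives a sharp upper bound for $v$ by a plane wave. The lower bound comes from a one-sided parabolic version of the Harnack type lemma of \cite{DeS11,dSRRV}. Related barrier arguments for \eqref{press} go back to \cite{CW90}.

\item \textbf{We have no monotonicity formula.} Our substitute is that an explicit increasing function of $S$ is superharmonic (Proposition \ref{super}). For $n=1$ this reduces to the semiconvexity of the interface found in \cite{CF79}. We cover $\Sigma$ using the Riesz measure of this function. At each singular point, either the nearby regular points carry a definite amount of this measure, or a blow-up consists of planar fronts which all end at the same time.
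\end{enumerate}

\subsection{Consequences and further comments}

\begin{enumerate}
\item {\bf Compactly supported data in the plane.} Let $n=2$, let $\supp u_0$ be compact, and let $t_*$ be the infimum of the times at which $u>0$ on $\supp u_0$. For $t>t_*$ the whole interface is $\FF(t)$. The sets $\{a\le S\le b\}$ with $a>t_*$ are compact in $\Omega$. By Theorem \ref{T4}, the singular times form a relatively closed null subset of $(t_*,\infty)$. At every other time $t>t_*$, the interface is a finite union of disjoint smooth closed curves, and $v$ is smooth up to it.

\item {\bf Sharpness.} Let $u_0$ be the sum of two Barenblatt profiles with disjoint supports. Then $S$ has a corner at the first contact point, so Theorem \ref{T1} cannot be improved to $C^1$. Next let $u_0=\chi_{B_1}+\chi_{B_3\setminus B_2}$. In the annulus $1<|x|<2$, the function $S$ is radial and tends to zero at the boundary, so it attains its maximum on a sphere. This sphere is singular and lies in a single $\FF(t)$. Thus (a) cannot hold for every $t$, and the bound in (b) cannot be lowered below $n-1$. We do not know whether $n-\frac23$ can be replaced by $n-1$.

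\item {\bf Unbounded data.} A solution with $u_0\in L^1$ is bounded at positive times. Our results apply to it from any such time on.
\end{enumerate}

Section \ref{S2} collects known tools. Theorems \ref{T1} and \ref{T2} are proved in Section \ref{S3}. Section \ref{S4} contains the Harnack type lemma, from which Theorem \ref{T3} is deduced in Section \ref{S5}. Section \ref{S6} proves Theorem \ref{T4}. Two estimates needed only for part (b) are in the Appendix.

\section{Preliminaries and auxiliary results}\label{S2}

The symbols $\nabla$, $D^2$ and $\Delta$ act on $x$ only. We set
$$
Q_r:=B_r\times(-r,r),\qquad P(x,t):=x_n+t .
$$
By a \textit{pressure} we mean $\frac m{m-1}u^{m-1}$, where $u\ge0$ is a continuous local weak solution of $u_t=\Delta u^m$. An example is the plane wave $P^+$. The class of pressures is invariant under rotations and under the scalings
\begin{equation}\label{scale}
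v\longmapsto\frac{\sigma}{r^2}\,v(x_0+rx,\,t_0+\sigma t),\qquad r,\sigma>0 .
\end{equation}
We use the following standard facts, for which we refer to \cite{V07}.

\begin{enumerate}
\item[(F1)] Problem \eqref{PME}--\eqref{data} has a unique bounded weak solution, and it is continuous for $t>0$. Let $u^\eps$ be the solution with datum $u_0+\eps$. Then $\eps\le u^\eps\le\|u_0\|_\infty+\eps$. The function $u^\eps$ is smooth for $t>0$, and up to $t=0$ over $\Omega$. As $\eps\to0$, it converges to $u$ locally uniformly in $\{t>0\}$.

\item[(F2)] (Aronson--B\'enilan \cite{AB79}.) The pressures $v^\eps$ satisfy
\begin{equation}\label{AB}
\Delta v^\eps\ge-\frac kt,\qquad k:=\frac{n}{n(m-1)+2}.
\end{equation}
The same holds for $v(\cdot,t)$ in the sense of distributions, for every $t>0$.

\item[(F3)] A pressure is smooth where it is positive. Every locally bounded sequence of pressures has a subsequence converging locally uniformly to a pressure.

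\item[(F4)] (Comparison.) Let $\Psi$ be smooth on a closed bounded cylinder, with $\Psi_t>0$, and suppose $\Psi_t\ge(m-1)\Psi\Delta\Psi+|\nabla\Psi|^2$ in $\{\Psi>0\}$. If a pressure lies below $\Psi^+$ on the parabolic boundary, then it lies below $\Psi^+$ in the cylinder.
\end{enumerate}

The next two lemmas are also known (see \cite{AuB94} and \cite{CF80}). We include their short proofs.

\begin{lemma}\label{HL}
Let $\gamma:=(m-1)k\in(0,1)$. For $x,y\in\R^n$ and $0<t<s$,
\begin{equation}\label{H}
v(x,t)\le\Big(\frac st\Big)^{\gamma}\left[v(y,s)+\frac{|x-y|^2}{4(s-t)}\right].
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{press} and \eqref{AB}, the function $f=t^\gamma v^\eps$ satisfies $f_t\ge s^{-\gamma}|\nabla f|^2$ up to time $s$. Its derivative along a line of velocity $b$ is therefore at least $-s^\gamma|b|^2/4$. Integrate from $(x,t)$ to $(y,s)$ and let $\eps\to0$.
\end{proof}

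Since $\gamma<1$, letting $s\to\infty$ in \eqref{H} shows that $S<\infty$. Taking $x=y$ shows that, for $x\in\Omega$, we have $v(x,t)>0$ if and only if $t>S(x)$.

\begin{lemma}[{\bf Finite speed of propagation}]\label{speed}
There is a universal $c_0>0$ with the following property. If $v(\cdot,t_1)=0$ in $B_r(x_0)$ and $v\le c_0r^2/\sigma$ in $B_r(x_0)\times[t_1,t_1+\sigma]$, then $v=0$ in $B_{r/2}(x_0)\times[t_1,t_1+\sigma]$.
\end{lemma}

\begin{proof}
By \eqref{scale} we may take $r=\sigma=1$ and $(x_0,t_1)=(0,0)$. Apply (F4) with
$$
\Psi=2c_0\Big(|x|^2-\frac12+\frac t4\Big),\qquad 2c_0=\frac1{8n(m-1)+16}. \qedhere
$$
\end{proof}

The choice $t_1=\inf_{B_r(x_0)}S$ and $\sigma=c_0r^2/\|v\|_\infty$ gives
\begin{equation}\label{taulow}
\tau(x_0,r)\ge\frac{c_0r^2}{\|v\|_\infty}\qquad\text{whenever }B_r(x_0)\subset\Omega .
\end{equation}
So $S$ is positive in $\Omega$ and has no local minimum.

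\begin{theorem}[{\bf Flat solutions are smooth}, {\cite[Theorem 1]{KKV18}}]\label{KKV}
There are universal $\delta_0,C>0$ such that the following holds. Let $v$ be a pressure in $B_1\times(-1,0]$ with $(0,0)\in\partial\{v>0\}$, and suppose that $(P-\delta)^+\le v\le(P+\delta)^+$ for some $\delta\le\delta_0$. Then, in $B_{1/2}\times(-\frac12,0]$, the free boundary is a $C^\infty$ hypersurface, $v$ is $C^\infty$ up to it, and $|\nabla v-e_n|+|v_t-1|\le C\delta$ in $\{v>0\}$.
\end{theorem}

\begin{remark}\label{twosided}
We need a version that is two-sided in time. Fix a universal $\delta_1\le\min\{\frac1{32},\frac{\delta_0}2,\frac1{4C}\}$, and let $v$ be a pressure with
\begin{equation}\label{flatv}
(P-\delta_1)^+\le v\le(P+\delta_1)^+\qquad\text{in }Q_2 .
\end{equation}
There is a free boundary point $(y_ne_n,\frac14)$ with $|y_n+\frac14|\le\delta_1$. Theorem \ref{KKV} applies at this point with $\delta=2\delta_1$, and its conclusion covers $Q_{1/8}$. Hence, in $B_{1/16}\times(-\frac18,\frac18)$, the set $\{v>0\}$ has the form $\{t>h(x)\}$ with $h\in C^\infty$ and $|h|<\frac18$. Moreover, $v$ is smooth up to the graph of $h$, and $\nabla v\ne0$ there.
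\end{remark}

Finally, we recall a density estimate \cite[Theorem 2.56]{AFP}. If $\lambda$ is a Radon measure and $E$ is a Borel set, then
\begin{equation}\label{density}
\limsup_{r\to0}\frac{\lambda(B_r(x))}{r^s}\ge b>0\ \text{ for all }x\in E\quad\Longrightarrow\quad \HH^s(E)\le\frac{C(s)}{b}\,\lambda(E).
\end{equation}

\section{Lipschitz regularity and non-degeneracy}\label{S3}

Define
$$
w(x,t):=\int_0^tu^m(x,s)\,ds,\qquad w^\eps(x,t):=\int_0^t(u^\eps)^m(x,s)\,ds .
$$
Then $w^\eps\to w$ locally uniformly. Over $\Omega$ we have $\{w>0\}=\{t>S(x)\}$ and
\begin{equation}\label{dual}
w^\eps_t=(u^\eps)^m,\qquad \Delta w^\eps=u^\eps-\eps\in[0,u^\eps].
\end{equation}
The point of the next lemma is that its constant does not depend on the size of $u$.

\begin{lemma}\label{bern}
There is a universal $L\ge1$ such that, if $u_0=0$ in $B_2$, then
$$
|\nabla w^\eps|\le L\,(w^\eps_t+w^\eps)\qquad\text{in }\big(B_{1/2}\times[0,1]\big)\cap\{w^\eps\le1\}.
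$$
\end{lemma}

\begin{proof}
We drop the index $\eps$. Let $a:=mu^{m-1}$ and $\LL:=\partial_t-a\Delta$. By \eqref{dual},
\begin{equation}\label{lin}
\LL(u^m)=0,\qquad\LL(\partial_iw)=0,\qquad\LL w\ge-(m-1)u^m .
\end{equation}
Set $g:=|\nabla w|$, $W:=1+w$, $\zeta:=1-|x|^2$, and
$$
\kappa:=1+\frac{2m}{m-1},\qquad\beta:=\frac1{4n},\qquad A:=(2n+4)\kappa+8n\kappa^2 .
$$
Define $M\geq1$ by $\beta M^2=2(A+1)$, and let $\Lambda:=m(A+4\kappa+3)$. It suffices to prove that
\begin{equation}\label{zZ}
z:=\zeta^\kappa W^{-\beta}g\;<\;Z:=Me^{\Lambda t}(u^m+w)\qquad\text{in }\overline B_1\times[0,1].
\end{equation}
On the parabolic boundary, $z=0<Z$. If \eqref{zZ} fails, there is a first time at which $z=Z$ at some point of $B_1$. At that point $g>0$ and, by \eqref{lin},
\begin{equation}\label{touch}
\LL z\ge\LL Z\ge(\Lambda-m)Z=(\Lambda-m)z .
\end{equation}
All computations below are made at this point.

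\smallskip
{\bf Step 1 -- An upper bound for $\LL z$.} Rotate so that $\nabla w=ge_1$, and put $G:=\sum_{i\ge2}\sum_{j\geq1}w_{ij}^2$. By \eqref{lin} we have $\LL g=-aG/g$. Also
$$
\nabla g=\Delta w\;e_1+\Big(-\sum_{i\ge2}w_{ii},\,w_{21},\dots,w_{n1}\Big),\qquad\text{so}\qquad|\nabla g|\le u+\sqrt{nG}.
$$
Write $z=e^\psi g$ with $\psi=\kappa\log\zeta-\beta\log W$. Since $\LL e^\psi\le e^\psi\LL\psi$, Young's inequality gives
\begin{align*}
\LL z&\le z\LL\psi-ae^\psi\frac Gg+2ae^\psi|\nabla\psi|\big(u+\sqrt{nG}\big)\\
&\le z\big(\LL\psi+na|\nabla\psi|^2\big)+2mu^me^\psi|\nabla\psi| .
\end{align*}
Direct differentiation and \eqref{lin} show that
$$
|\nabla\psi|\le\frac{2\kappa}\zeta+\beta\frac gW,\qquad
\LL\psi\le\frac{(2n+4)\kappa a}{\zeta^2}+\beta(m-1)\frac{u^m}W-\beta a\frac{g^2}{W^2}.
$$
In particular $e^\psi|\nabla\psi|\le2\kappa+\beta z/W$. Now use $2n\beta^2=\beta/2$, $3\beta\le1$ and $u^m\le Z=z$ to obtain
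\begin{equation}\label{Lz}
\frac{\LL z}{z}\le a\left(\frac A{\zeta^2}-\frac\beta2\,\frac{g^2}{W^2}\right)+m\frac{u^m}W+4m\kappa .
\end{equation}

{\bf Step 2 -- The contradiction.} Let $Y:=(u^m+w)/(1+w)$, which lies between $u^m$ and $1$. From $z=Z$ we get $g/W\ge M\zeta^{-\kappa}Y$. By \eqref{touch}, \eqref{Lz} and the choice of $M$ and $\Lambda$,
\begin{equation}\label{final}
A+2\le u^{m-1}\left(A\zeta^{-2}-(A+1)\zeta^{-2\kappa}Y^2\right)+Y .
\end{equation}
If $u\ge1$, then $Y\ge1$ and the bracket is at most $-Y^2$. So the right-hand side is at most $0$.

If $u<1$, then $u^m\le Y\le1$, and \eqref{final} forces the bracket to be positive. Hence $u^m\le Y\le\zeta^{\kappa-1}$, which means $u^{m-1}\le\zeta^2$. So the right-hand side is at most $A+1$. Both cases contradict \eqref{final}.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{T1}}]
Suppose first that $u_0=0$ in $B_2$, and let $|e|=1$. By Lemma \ref{bern}, the function
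$$
s\longmapsto e^{Ls}\min\{w^\eps(x+se,\,t+Ls),1\}
$$
is non-decreasing as long as the point stays in $B_{1/2}\times[0,1]$. Let $\eps\to0$. For $x,y\in B_{1/2}$, we find that $S(x)<t$ and $t+L|x-y|\le1$ imply $S(y)<t+L|x-y|$. Thus $\min\{S,1\}$ is $L$-Lipschitz in $B_{1/2}$.

In general, let $t_1:=\inf_{B_r(x_0)}S$ and $\tau:=\tau(x_0,r)>0$. Then $u(\cdot,t_1)$ satisfies \eqref{data} and vanishes in $B_r(x_0)$. Restart the equation at time $t_1$, and rescale space by $r/2$ and time by $2\tau$. By the first case, $\min\{S-t_1,2\tau\}$ is $(4L\tau/r)$-Lipschitz in $B_{r/4}(x_0)$. It equals $\tau$ at $x_0$, so it is smaller than $2\tau$ in $B_{r/(4L)}(x_0)$. This proves \eqref{lip} with $C_0=4L$. For the last assertion take $r=d(x_0)$.
\end{proof}

Since $S$ is continuous and has no local minimum, $\FF(t)=\{S=t\}$, as stated in the Introduction.

\begin{proof}[{\bf Proof of Theorem \ref{T2}}]
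Let $\tau:=\tau(x_0,r)$. Theorem \ref{T1}, applied in $B_{d(x_0)}(x_0)$, gives $\tau\le C_0tr/d(x_0)\le t/2$. If we had $v\le c_0r^2/\tau$ in $B_r(x_0)\times[t-\tau,t]$, Lemma \ref{speed} would give $\tau(x_0,r/2)=0$, against \eqref{taulow}. So $v>c_0r^2/\tau$ somewhere in that cylinder. By \eqref{H} with $x=y$,
\begin{equation}\label{nondeg}
\sup_{B_r(x_0)}v(\cdot,t)\ge\frac{c_0\,r^2}{2\,\tau(x_0,r)}\ge\frac{c_0}{2C_0}\,\frac{d(x_0)}t\,r .
\end{equation}

By (F2), $\nu:=\Delta v(\cdot,t)+k/t$ is a non-negative Radon measure. The function $f:=v(\cdot,t)+\frac k{2nt}|x-x_0|^2$ is non-negative and continuous, with $\Delta f=\nu$ and $f(x_0)=0$. Hence
$$
\sup_{B_r(x_0)}f\le Cr^{1-n}\int_{\partial B_{2r}(x_0)}f\,d\HH^{n-1}\le C\int_0^{2r}\frac{\nu(B_s(x_0))}{s^{n-1}}\,ds .
$$
With \eqref{nondeg}, this gives $\limsup_{s\to0}s^{1-n}\nu(B_s(x_0))\ge c\,d(x_0)/t$ at every $x_0\in\FF(t)$. We conclude by \eqref{density}.
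\end{proof}

\section{A Harnack type lemma}\label{S4}

We now show that a gap between a pressure and a plane wave reaches the free boundary. As in \cite[Section 4]{dSRRV}, the proof has an interior step and a barrier step.

\begin{lemma}\label{harnack}
Let $v$ be a pressure in $Q_3$ with $v\le P^+$, and suppose that $v<P$ at some point $(x_1,t_1)\in Q_3$. Then $v$ vanishes in a neighborhood of each point of $Q_3\cap\{P=0\}\cap\{t>t_1\}$.
\end{lemma}

\begin{proof}
{\bf Step 1 -- The gap spreads in the interior.} Near a point where $v=P>0$, the function $\phi:=P-v\ge0$ is smooth and solves the uniformly parabolic equation
$$
\phi_t=(m-1)v\Delta\phi+(e_n+\nabla v)\cdot\nabla\phi .
$$
By the strong maximum principle, $\phi$ vanishes in a backward neighborhood of that point. If the point were later than $t_1$, we could continue along the segment to $(x_1,t_1)$, which lies in the convex set $Q_3\cap\{P>0\}$. This would give $\phi(x_1,t_1)=0$. Therefore
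\begin{equation}\label{gap}
v<P\qquad\text{in }Q_3\cap\{P>0\}\cap\{t>t_1\}.
\end{equation}

{\bf Step 2 -- A barrier carries the gap to the front.} Move the given point of $\{P=0\}$ to the origin; this does not change $P$. Let $D:=B_\rho\times(-2\rho^2,\rho^2)$. We take $\rho\le\min\{\frac1{32},\frac1{16n(m-1)}\}$ so small that \eqref{gap} applies in $\overline D\cap\{P>0\}$. For $0<\sigma\le\frac18$ define
$$
\Psi:=P-\sigma\varphi,\qquad\varphi:=P+\frac t2-|x|^2+\frac{\rho^2}4 .
$$
In $\overline D$ we have
$$
\Psi_t=1-\tfrac32\sigma,\qquad|\nabla\Psi|^2=|(1-\sigma)e_n+2\sigma x|^2\le1-\tfrac74\sigma,\qquad\Delta\Psi=2n\sigma,\qquad|\Psi|\le2\rho .
$$
Hence $\Psi_t-(m-1)\Psi\Delta\Psi-|\nabla\Psi|^2\ge\sigma\big(\frac14-4n(m-1)\rho\big)\ge0$.

On the parabolic boundary of $D$ we have $\varphi\le P-\rho^2/4$. On the part where $P\le\rho^2/4$, it follows that $\Psi^+\ge P^+\ge v$. The part where $P\ge\rho^2/4$ is compact, so \eqref{gap} gives $v\le\Psi$ there if $\sigma$ is small. By (F4), $v\le\Psi^+$ in $D$. Since $\Psi(0,0)=-\sigma\rho^2/4<0$, the lemma follows.
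\end{proof}

\section{From flat fronts to flat solutions}\label{S5}

Suppose that $S$ is $\eta$-flat in $B_r(x_0)$ with slope $\xi$. Let $\rho:=r/20$, and let $O$ be a rotation with $Oe_n=-\xi/|\xi|$. We define the \textit{normalized pressure}
$$
\hat v(x,t):=\frac{|\xi|}\rho\,v\big(x_0+\rho Ox,\;S(x_0)+\rho|\xi|t\big).
$$
Its arrival time $\hat S$ satisfies
\begin{equation}\label{Shat}
|\hat S(x)+x_n|\le20\eta\qquad\text{in }B_{20}.
\end{equation}

\begin{proposition}\label{flatflat}
For each $\delta>0$ there is $\eta=\eta(n,m,\delta)>0$ such that, if $S$ is $\eta$-flat in $B_r(x_0)$, then
$$
(P-\delta)^+\le\hat v\le(P+\delta)^+\qquad\text{in }Q_2 .
$$
\end{proposition}

\begin{proof}
Suppose not. Take normalized pressures $\hat v_j$, possibly of different solutions, for which $\eta_j\to0$ and the conclusion fails.

\smallskip
{\bf Step 1 -- Upper bound.} Let $(x,t)\in Q_3$ and $\sigma:=P(x,t)+20\eta_j$. If $\sigma\le0$, then $\hat v_j(x,t)=0$ by \eqref{Shat}. If $\sigma>0$, let $(y,s):=(x-2\sigma e_n,t+\sigma)$. Then $|y|<20$ and $P(y,s)=-20\eta_j$, so $\hat v_j(y,s)=0$. Moreover $|x-y|^2/(4(s-t))=\sigma$.

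The bracket in \eqref{H} scales like $v$ under \eqref{scale}. The ratio of the original times tends to $1$ uniformly, because $r|\xi|\le\eta_jS(x_0)$. Thus
\begin{equation}\label{upper}
\hat v_j\le(1+o(1))\,(P+20\eta_j)^+\qquad\text{in }Q_3 .
\end{equation}
By (F3), a subsequence converges locally uniformly in $Q_3$ to a pressure $\hat v_\infty\le P^+$.

\smallskip
{\bf Step 2 -- Lower bound.} Suppose that $\hat v_\infty<P$ at some point of $\overline Q_2$. Let $(x_2,t_2):=(-\frac52e_n,\frac52)$. By Lemma \ref{harnack}, $\hat v_\infty=0$ in $\overline B_s(x_2)\times[t_2-2s,t_2+2s]$ for some $s>0$. On the bottom of this cylinder $P\le-s$, so $\hat v_j$ vanishes there for large $j$. Lemma \ref{speed} then gives $\hat S_j(x_2)\ge t_2+2s$ for large $j$, which contradicts \eqref{Shat}.

Hence $\hat v_j\to P^+$ uniformly in $\overline Q_2$. Together with \eqref{upper}, this gives the conclusion for large $j$, a contradiction.
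\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{T3}}]
Let $\bar\eta$ correspond to $\delta=\delta_1$ in Proposition \ref{flatflat}. Then $\hat v$ satisfies \eqref{flatv}. By Remark \ref{twosided}, all points of $B_{\rho/16}(x_0)=B_{r/320}(x_0)$ are regular. If $S$ is differentiable at $x_0$ with $\nabla S(x_0)\ne0$, then $S$ is $\bar\eta$-flat in every sufficiently small ball centered at $x_0$.
\end{proof}

\section{Size of the singular set}\label{S6}

\subsection{A superharmonic function of the arrival time}

Let $\Theta$ be a primitive of $t^{-mk}$ on $(0,\infty)$. For $n=2$ we may take $\Theta(t)=\log t$.

\begin{proposition}\label{super}
The function $U:=\Theta(S)$ is superharmonic in $\Omega$.
\end{proposition}

\begin{proof}
Let $B$ be a ball with $\overline B\subset\Omega$, and let $H$ be the harmonic function in $B$ which equals $U$ on $\partial B$. Then $h:=\Theta^{-1}(H)$ is positive and satisfies $\Delta h=mk|\nabla h|^2/h$. Consider $f^\eps(x):=w^\eps(x,h(x))$. We drop $\eps$ from $u$ and $v$, and evaluate them at $(x,h(x))$. By \eqref{dual},
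$$
\Delta f^\eps=u-\eps+2\nabla u^m\cdot\nabla h+(u^m)_t|\nabla h|^2+u^m\Delta h .
$$
We have $\nabla u^m=u\nabla v$. By \eqref{AB} and the identity $(m-1)uv=mu^m$,
$$
(u^m)_t=uv_t\ge u|\nabla v|^2-\frac{mk}h\,u^m .
$$
Consequently
$$
\Delta f^\eps\ge-\eps+u\big(1+2\nabla v\cdot\nabla h+|\nabla v|^2|\nabla h|^2\big)\ge-\eps .
$$
So $w(x,h(x))$ is subharmonic in $B$. It is non-negative, and it vanishes on $\partial B$, where $h=S$. Hence it vanishes in $B$. This means $h\le S$, that is, $H\le U$ in $B$.
\end{proof}

From now on $\mu:=-\Delta U$, a non-negative Radon measure on $\Omega$.

\subsection{Blow-ups and a Liouville type lemma}

Fix $x_0\in\Sigma$ and a ball $\overline B_{r_0}(x_0)\subset\Omega$, and let $t_0:=S(x_0)$. Let $r_j$ maximize $\tau(x_0,r)/r^3$ over $[1/j,r_0]$, and put $\tau_j:=\tau(x_0,r_j)$. By \eqref{taulow}, $r_j\to0$. Hence $\tau_j\to0$, and
\begin{equation}\label{doubling}
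\tau(x_0,Rr_j)\le R^3\tau_j\qquad\text{for }1\le R\le r_0/r_j .
\end{equation}
Define
$$
S_j(x):=\frac{S(x_0+r_jx)-t_0}{\tau_j},\qquad v_j(x,t):=\frac{\tau_j}{r_j^2}\,v(x_0+r_jx,t_0+\tau_jt),\qquad\Sigma_j:=\frac{\Sigma-x_0}{r_j}.
$$
By \eqref{lip} and \eqref{doubling}, $S_j$ is $C_0R^2$-Lipschitz in $B_{R/C_0}$. Along a subsequence, $S_j$ converges locally uniformly to a locally Lipschitz function $S_\infty$ on $\R^n$, with
\begin{equation}\label{norm}
S_\infty(0)=0,\qquad\min_{\overline B_1}S_\infty=-1 .
\end{equation}
The functions $[\Theta(t_0+\tau_jS_j)-\Theta(t_0)]/(\Theta'(t_0)\tau_j)$ have the same limit. So $S_\infty$ is superharmonic, and
\begin{equation}\label{muj}
\mu_j:=\frac{\mu(x_0+r_j\,\cdot\,)}{\Theta'(t_0)\,\tau_j\,r_j^{n-2}}\ \rightharpoonup\ -\Delta S_\infty
\end{equation}
as Radon measures. Let $T:=\sup S_\infty\in[0,\infty]$. We call a point $y$ \textit{good} if $S_\infty$ is differentiable at $y$ and $\nabla S_\infty(y)\ne0$. At a good point $S_\infty(y)<T$.

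\begin{lemma}[{\bf Compactness}]\label{compact}
Along a subsequence, $v_j$ converges locally uniformly in $\R^n\times(-\infty,T)$ to a pressure $v_\infty$ with the following properties.
\begin{enumerate}
\item[(i)] $\Delta v_\infty\ge0$, and $v_\infty$ is non-decreasing in $t$.
\item[(ii)] If $t\le S_\infty(x)$, then $v_\infty(x,t)=0$. If $v_\infty(\cdot,t)=0$ near $x$, then $t\le S_\infty(x)$.
\item[(iii)] Each good point $y$ has a neighborhood which misses $\Sigma_j$ for all large $j$. Moreover, $S_\infty$ is smooth near $y$. Near $(y,S_\infty(y))$ we have $\{v_\infty>0\}=\{t>S_\infty\}$, and $v_\infty$ is smooth up to the boundary of this set, with $\nabla v_\infty\neq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Given $s<T$, choose $y$ with $S_\infty(y)>s$. Then $v_j(y,s)=0$ for large $j$, and \eqref{H} bounds $v_j$ locally uniformly in $\{t<s\}$. So (F3) gives the convergence. Since $\tau_j\to0$, (i) follows from \eqref{AB} and \eqref{H}.

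The first claim in (ii) follows from $S_j\to S_\infty$. For the second, (i) gives $v_\infty=0$ in $\overline B_\rho(x)\times(-\infty,t]$ for some $\rho>0$. Choose $t_1<t$ below the minimum of $S_\infty$ on $\overline B_\rho(x)$. For large $j$, Lemma \ref{speed} applies to $v_j$ in $B_\rho(x)\times[t_1,t]$ and gives $S_j(x)\ge t$.

Let $y$ be good. If $\rho$ is small and then $j$ is large, $S$ is $\bar\eta$-flat in $B_{\rho r_j}(x_0+r_jy)$, with slope $\tau_j\nabla S_\infty(y)/r_j$. By Theorem \ref{T3}, $B_{\rho/320}(y)$ misses $\Sigma_j$. The corresponding normalized pressures satisfy \eqref{flatv}. For small $\rho$ they converge to a rescaling of $v_\infty$ centered at $(y,S_\infty(y))$. So Remark \ref{twosided} applies to this rescaling. By (ii), the smooth graph which it provides is the graph of $S_\infty$.
\end{proof}

For $x\in\Sigma$, we measure the spread of the nearby singular times by
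$$
\omega(x,\rho):=\max\big\{|S(y)-S(x)|:\ y\in\Sigma\cap\overline B_\rho(x)\big\}.
$$

\begin{lemma}[{\bf Liouville type lemma}]\label{liouville}
Let $x_0\in\Sigma$, and suppose that
\begin{equation}\label{small}
\mu\big(\overline B_\rho(x_0)\setminus\Sigma\big)=o\big(\rho^{n-2}\omega(x_0,\rho)\big)\qquad\text{as }\rho\to0 .
\end{equation}
Then $S_\infty$ is a concave piecewise affine function of one variable, with maximum $0$, and
\begin{equation}\label{large}
r_j^{n-2}\,\omega(x_0,r_j)=o\big(\mu(B_{r_j}(x_0))\big)\qquad\text{as }j\to\infty .
\end{equation}
\end{lemma}

\begin{proof}
In Steps 1 and 2 we fix a good point $y$, and write $V:=v_\infty$ and $q:=\Delta V\ge0$. Taking the Laplacian of \eqref{press}, we find that in $\{V>0\}$
\begin{equation}\label{q}
q_t=(m-1)V\Delta q+2m\nabla V\cdot\nabla q+(m-1)q^2+2|D^2V|^2 .
\end{equation}

{\bf Step 1 -- $V$ is a plane wave near $(y,S_\infty(y))$.} For each $R$, the ratio $\omega(x_0,Rr_j)/\tau_j$ is bounded. So \eqref{small} gives $\mu_j(B_R\setminus\Sigma_j)\to0$. By \eqref{muj} and Lemma \ref{compact}(iii), $S_\infty$ is harmonic in a small ball around $y$.

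Let $\Gamma$ be the graph of $S_\infty$ over that ball. Since $V$ is smooth up to $\Gamma$, we may differentiate \eqref{press} there. On $\Gamma$ we obtain
\begin{equation}\label{onG}
V_t=|\nabla V|^2,\qquad\nabla V_t=(m-1)q\nabla V+2D^2V\,\nabla V,\qquad V_{tt}=(m-1)qV_t+2\nabla V\cdot\nabla V_t .
\end{equation}
Differentiating $V(x,S_\infty(x))=0$ once gives $\nabla S_\infty=-\nabla V/|\nabla V|^2$. Differentiating twice and using \eqref{onG} gives
$$
0=q+2\nabla V_t\cdot\nabla S_\infty+V_{tt}|\nabla S_\infty|^2+V_t\Delta S_\infty=mq+|\nabla V|^2\Delta S_\infty .
$$
Hence $q=0$ on $\Gamma$. As $q\ge0$ in $\{V>0\}$, on $\Gamma$ we have $(\nabla q,q_t)=b\,(\nabla V,V_t)$ with $b\ge0$. There \eqref{q} becomes
$$
b|\nabla V|^2=2mb|\nabla V|^2+2|D^2V|^2 .
$$
So $D^2V=0$ on $\Gamma$. By \eqref{onG}, the whole space-time Hessian of $V$ vanishes on $\Gamma$. Thus $\nabla V$ is constant along $\Gamma$, and $S_\infty$ agrees with a non-constant affine function $\ell$ in some ball $B_\rho(y)$.

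It follows that $S$ is $o(1)$-flat in $B_{\rho r_j}(x_0+r_jy)$ as $j\to\infty$. Proposition \ref{flatflat}, used with arbitrarily small $\delta$, now shows that near $(y,\ell(y))$
$$
V=P_\ell^+,\qquad\text{where }P_\ell(x,t):=\frac{t-\ell(x)}{|\nabla\ell|^2}.
$$

{\bf Step 2 -- $S_\infty=\ell$ in a half-space.} Take $t_1<T$ slightly larger than $\ell(y)$, so that $V=P_\ell$ near $X_1:=(y,t_1)$. We claim that $V=P_\ell$ in $\{P_\ell>0\}\cap\{t<t_1\}$.

Let $X$ belong to this set. Suppose that $V>0$ on an initial piece $[X_1,X']$ of the segment $[X_1,X]$. Then $V>0$ in a convex neighborhood $N$ of that piece. By \eqref{q}, $q$ is a non-negative supersolution of a linear parabolic equation in $N$, and $q(X_1)=0$. The strong maximum principle gives $q=0$ in $N\cap\{t<t_1\}$. Then $D^2V=0$ there by \eqref{q}, and $V$ is affine in $(x,t)$ by \eqref{press}. So $V=P_\ell$ on $[X_1,X']$. Since $P_\ell$ has a positive lower bound on $[X_1,X]$, the function $V$ cannot have a first zero on this segment. The claim follows.

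Now let $\ell(x)<t_1$. By the claim, $V(x,t)>0$ for $\ell(x)<t<t_1$, and $V(x,\ell(x))=0$. By monotonicity, $V(x,t)=0$ for $t\le\ell(x)$. Lemma \ref{compact}(ii) gives $S_\infty=\ell$ in $\{\ell<t_1\}$.

\smallskip
{\bf Step 3 -- Conclusion.} Consider the half-spaces given by two good points. If the two gradients do not point in opposite directions, these half-spaces overlap, and the two affine functions coincide. So the gradient takes at most two values at good points, and if there are two, they point in opposite directions. At almost every other point $\nabla S_\infty=0$. Hence $S_\infty(x)=f(x\cdot e)$ for a unit vector $e$.

The function $f$ is concave, because $S_\infty$ is superharmonic. Its derivative takes at most one positive and one negative value. Therefore every point where $S_\infty<T$ is good.

By Lemma \ref{compact}(iii), a limit of points of $\Sigma_j$ is not good, so it lies in $\{S_\infty=T\}$. Since $0\in\Sigma_j$, we get $T=0$ and
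$$
\frac{\omega(x_0,r_j)}{\tau_j}=\max_{\Sigma_j\cap\overline B_1}|S_j|\longrightarrow0 .
$$
Finally, $S_\infty$ has a maximum at $0$ and, by \eqref{norm}, is not constant in $B_1$. So it is not harmonic in $B_1$, and $\liminf_j\mu_j(B_1)>0$ by \eqref{muj}. These two facts give \eqref{large}.
\end{proof}

\subsection{Proof of the partial regularity theorem}

The following is a variant of Eilenberg's coarea inequality. The symbol $\int^*$ denotes the upper integral.

\begin{lemma}\label{cover}
Let $\lambda$ be a Radon measure on $\Omega$, let $K\subset\Sigma$ be compact, and let $N>0$. Denote by $E(\lambda,N)$ the set of $x\in K$ such that
\begin{equation}\label{cov}
\rho^{n-2}\omega(x,\rho)\le N\lambda\big(\overline B_\rho(x)\big)
\end{equation}
for arbitrarily small $\rho>0$. Then
$$
\int^*\HH^{n-2}\big(E(\lambda,N)\cap\FF(t)\big)\,dt\le C(n)\,N\lambda(K).
$$
\end{lemma}

\begin{proof}
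Fix a large integer $i$. By Besicovitch's theorem, $E:=E(\lambda,N)$ is covered, with bounded overlap, by countably many balls $\overline B_{\rho_l}(x_l)$ that satisfy \eqref{cov}, with $x_l\in E$ and $\rho_l\le1/i$. Such a ball meets $E\cap\FF(t)$ only if $t$ lies in the interval $I_l:=\{t:|t-S(x_l)|\le\omega(x_l,\rho_l)\}$. Put $f_i:=\sum_l\rho_l^{n-2}\chi_{I_l}$. Then
$$
\HH^{n-2}(E\cap\FF(t))\le C\liminf_{i\to\infty}f_i(t),\qquad\int f_i\,dt\le CN\lambda\big(\{\dist(\cdot,K)\le1/i\}\big).
$$
Fatou's lemma finishes the proof.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{T4}(a)}]
Let $K\subset\Sigma$ be compact, and let $\mu'$ be the restriction of $\mu$ to $\Omega\setminus\Sigma$. Set $K':=\bigcup_{N\in\mathbb N}E(\mu',N)$. Since $\mu'(K)=0$, Lemma \ref{cover} gives $\HH^{n-2}(K'\cap\FF(t))=0$ for almost every $t$.

Every point of $K\setminus K'$ satisfies \eqref{small}. By Lemma \ref{liouville}, it belongs to $E(\mu,N)$ for every $N>0$. Lemma \ref{cover} with $N\to0$ gives $\HH^{n-2}((K\setminus K')\cap\FF(t))=0$ for almost every $t$. Since $\Sigma$ is a countable union of compact sets, (a) follows.
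\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{T4}(b)}]
Fix $\alpha\in(\frac43,2)$ and let $s:=n-2+\alpha$. Choose $\theta\in(0,1)$ with
\begin{equation}\label{theta}
(2-\alpha)(1+\theta)<2\alpha-2 .
\end{equation}
Let $B$ be a ball with $\overline B\subset\Omega$, and let $I:=S(\overline B)$. By Lemma \ref{energy}, the function
$$
e(x):=\int_I\big|\partial_tv^{\frac{1+\theta}2}(x,t)\big|^2dt
$$
belongs to $L^1(B)$. By \eqref{density}, $\HH^s$-almost every $x_0\in B$ satisfies
\begin{equation}\label{growth}
\mu(B_r(x_0))+\int_{B_r(x_0)}e\,dx=O(r^s)\qquad\text{as }r\to0 .
\end{equation}
We claim that every such point is regular. This gives $\HH^s(\Sigma)=0$ for all $s\in(n-\frac23,n)$, and (b) follows because $S$ is locally Lipschitz. In the rest of the proof, constants may depend on $x_0$.

By Lemma \ref{potential}, there is an affine function $\ell$ with $r^{-n}\int_{B_r(x_0)}|U-\ell|\le Cr^\alpha$. As $U$ is Lipschitz near $x_0$ and $\alpha>1$, it is differentiable at $x_0$, with tangent plane $\ell$. If $\nabla\ell\ne0$, then $x_0$ is regular by Theorem \ref{T3}.

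Suppose that $\nabla\ell=0$. The mean value inequality for the subharmonic function $U(x_0)-U$ then gives $\tau(x_0,r)\le Cr^\alpha$. Let $t_0:=S(x_0)$. By \eqref{nondeg}, $\sup_{B_r(x_0)}v(\cdot,t_0)\ge cr^{2-\alpha}$. By (F2) and the mean value inequality, the average of $v(\cdot,t_0)$ over $B_{2r}(x_0)$ is at least $cr^{2-\alpha}-Cr^2$.

On the other hand, $v$ vanishes in $B_{2r}(x_0)$ at time $t_0-\tau(x_0,2r)$. The Cauchy--Schwarz inequality in $t$ gives $v(x,t_0)^{1+\theta}\le\tau(x_0,2r)\,e(x)$ for almost every $x$ in this ball. By Jensen's inequality and \eqref{growth}, for small $r$,
$$
c\,r^{(2-\alpha)(1+\theta)}\le r^{-n}\int_{B_{2r}(x_0)}v(x,t_0)^{1+\theta}dx\le Cr^{\alpha+s-n}=Cr^{2\alpha-2}.
$$
This contradicts \eqref{theta}.
\end{proof}

\appendix
\section{Appendix}

\subsection{An energy estimate for the pressure}

\begin{lemma}\label{energy}
For every $\theta\in(0,1)$ we have $\partial_tv^{\frac{1+\theta}2}\in L^2_{\rm loc}(\R^n\times(0,\infty))$.
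\end{lemma}

\begin{proof}
Let $0\le\zeta\in C_c^\infty(\R^n\times(0,\infty))$ and write $v$ for $v^\eps$, with $\eps\le1$. It suffices to bound the integral of $X:=\zeta^4v^{\theta-1}v_t^2$ independently of $\eps$.

On $\supp\zeta$ we have $v\le C$ and $v\Delta v\ge-Cv$. So \eqref{press} gives
\begin{equation}\label{pointwise}
|\nabla v|^2\le|v_t|+Cv,\qquad v_t\big(\theta|\nabla v|^2+2v\Delta v\big)\ge c\,v_t^2-Cv^2 .
\end{equation}
For the second inequality, note that the two factors are non-negative and comparable where $\Delta v\ge0$. Where $\Delta v<0$, the second factor equals $\theta v_t+O(v)$.

We integrate $\partial_t(\zeta^4v^\theta|\nabla v|^2)$ over space-time and integrate by parts in $x$:
$$
\iint\zeta^4v^{\theta-1}v_t\big(\theta|\nabla v|^2+2v\Delta v\big)=\iint\Big(4\zeta^3\zeta_t\,v^\theta|\nabla v|^2-8\zeta^3v^\theta v_t\,\nabla\zeta\cdot\nabla v\Big).
$$
By \eqref{pointwise}, the left-hand side is at least $c\iint X-C$. The integrand on the right is at most $C(1+X^{1/2}+X^{3/4})$ on $\supp\zeta$. Young's inequality gives $\iint X\le C$.
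\end{proof}

\subsection{A pointwise expansion for superharmonic functions}

The last lemma is classical potential theory, in the style of Calder\'on and Zygmund.

\begin{lemma}\label{potential}
Let $U$ be superharmonic near $0$, let $\mu=-\Delta U$, and let $1<\alpha<2$. If $\mu(B_r)=O(r^{n-2+\alpha})$, then there is an affine function $\ell$ with $r^{-n}\int_{B_r}|U-\ell|=O(r^\alpha)$.
\end{lemma}

\begin{proof}
Up to a harmonic function, $U(x)=\int_{B_{r_0}}\mathcal E(x-y)\,d\mu(y)$, where $\mathcal E$ is the fundamental solution of $-\Delta$. Let $\ell_y$ be the first order Taylor polynomial of $\mathcal E(\cdot-y)$ at $0$. Since $\alpha>1$, the integral $\ell:=\int_{B_{r_0}}\ell_y\,d\mu(y)$ converges. The average of $|\mathcal E(\cdot-y)-\ell_y|$ over $B_r$ is at most $Cr|y|^{1-n}$ if $|y|<2r$, and at most $Cr^2|y|^{-n}$ if $|y|\ge2r$. Integrate against $\mu$ over dyadic annuli. The first region contributes $O(r^\alpha)$ because $\alpha>1$, and the second does so because $\alpha<2$.
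\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AFP} L. Ambrosio, N. Fusco and D. Pallara, \textit{Functions of Bounded Variation and Free Discontinuity Problems}. Oxford University Press, 2000.

\bibitem{An88} S. B. Angenent, Analyticity of the interface of the porous media equation after the waiting time. \textit{Proc. Amer. Math. Soc.} 102 (1988), 329--336.

\bibitem{AA01} S. B. Angenent and D. G. Aronson, Non-axial self-similar hole filling for the porous medium equation. \textit{J. Amer. Math. Soc.} 14 (2001), 737--782.

\bibitem{AB79} D. G. Aronson and Ph. B\'enilan, R\'egularit\'e des solutions de l'\'equation des milieux poreux dans $\R^N$. \textit{C. R. Acad. Sci. Paris} 288 (1979), 103--105.

\bibitem{AG93} D. G. Aronson and J. Graveleau, A self-similar solution to the focusing problem for the porous medium equation. \textit{European J. Appl. Math.} 4 (1993), 65--81.

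\bibitem{AV87} D. G. Aronson and J. L. V\'azquez, Eventual $C^\infty$-regularity and concavity for flows in one-dimensional porous media. \textit{Arch. Rational Mech. Anal.} 99 (1987), 329--348.

\bibitem{AuB94} G. Auchmuty and D. Bao, Harnack-type inequalities for evolution equations. \textit{Proc. Amer. Math. Soc.} 122 (1994), 117--129.

\bibitem{Caf87} L. A. Caffarelli, A Harnack inequality approach to the regularity of free boundaries. Part I: Lipschitz free boundaries are $C^{1,\alpha}$. \textit{Rev. Mat. Iberoamericana} 3 (1987), 139--162.

\bibitem{CF79} L. A. Caffarelli and A. Friedman, Regularity of the free boundary for the one-dimensional flow of gas in a porous medium. \textit{Amer. J. Math.} 101 (1979), 1193--1218.

\bibitem{CF80} L. A. Caffarelli and A. Friedman, Regularity of the free boundary of a gas flow in an $n$-dimensional porous medium. \textit{Indiana Univ. Math. J.} 29 (1980), 361--391.

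\bibitem{CVW87} L. A. Caffarelli, J. L. V\'azquez and N. I. Wolanski, Lipschitz continuity of solutions and interfaces of the $N$-dimensional porous medium equation. \textit{Indiana Univ. Math. J.} 36 (1987), 373--401.

\bibitem{CW90} L. A. Caffarelli and N. I. Wolanski, $C^{1,\alpha}$ regularity of the free boundary for the $N$-dimensional porous media equation. \textit{Comm. Pure Appl. Math.} 43 (1990), 885--902.

\bibitem{dSRRV} J. V. da Silva, G. C. Rampasso, G. C. Ricarte and H. A. Vivas, Free boundary regularity for a class of one-phase problems with non-homogeneous degeneracy. arXiv:2103.11028 (2021).

\bibitem{DH98} P. Daskalopoulos and R. Hamilton, Regularity of the free boundary for the porous medium equation. \textit{J. Amer. Math. Soc.} 11 (1998), 899--965.

\bibitem{DHL01} P. Daskalopoulos, R. Hamilton and K. Lee, All time $C^\infty$-regularity of the interface in degenerate diffusion: a geometric approach. \textit{Duke Math. J.} 108 (2001), 295--327.

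\bibitem{DeS11} D. De Silva, Free boundary regularity for a problem with right hand side. \textit{Interfaces Free Bound.} 13 (2011), 223--238.

\bibitem{FRS24} A. Figalli, X. Ros-Oton and J. Serra, The singular set in the Stefan problem. \textit{J. Amer. Math. Soc.} 37 (2024), 305--389.

\bibitem{KKV18} C. Kienzler, H. Koch and J. L. V\'azquez, Flatness implies smoothness for solutions of the porous medium equation. \textit{Calc. Var. Partial Differential Equations} 57 (2018), Paper No. 18.

\bibitem{K99} H. Koch, \textit{Non-Euclidean Singular Integrals and the Porous Medium Equation}. Habilitation thesis, Heidelberg, 1999.

\bibitem{TZ24} J. Tong and Y. P. Zhang, Convergence of free boundaries in the incompressible limit of tumor growth models. arXiv preprint (2024).

\bibitem{V07} J. L. V\'azquez, \textit{The Porous Medium Equation. Mathematical Theory}. Oxford University Press, 2007.

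\bibitem{W00} B. White, The size of the singular set in mean curvature flow of mean-convex sets. \textit{J. Amer. Math. Soc.} 13 (2000), 665--695.

\end{thebibliography}

\end{document}
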